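\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{{\,\rm d}}
\newcommand{\la}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Global weak solutions of the Boltzmann equation]{Global weak solutions
of the inhomogeneous Boltzmann equation for large data via an influx of energy}
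\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Boltzmann equation, weak solution, hard potential, entropy identity}
\subjclass[2020]{35Q20, 82C40}

\begin{document}

\begin{abstract}
We study the Boltzmann equation on the three-dimensional torus for cut-off hard
potentials of exponent $0<\gamma<1$. We show that every continuous initial value
with Gaussian decay, of any size, has a global continuous solution which needs no
renormalisation, conserves mass and momentum, and satisfies the entropy identity.
Its energy is finite but not conserved: it increases during one arbitrarily short
time interval. We also show that the initial values with a global
energy-conserving solution are dense in $L^1$.
\end{abstract}

\maketitle

\section{Introduction}

The inhomogeneous Boltzmann equation on the torus $\T^3=\R^3/\mathbb Z^3$ reads
\begin{equation}\label{IBE}
\partial_t f+v\cdot\nabla_x f=Q(f,f),\quad (t,x,v)\in[0,\infty)\times\T^3\times\R^3,
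\end{equation}
with the collision operator
\[
Q(f,f)=\int_{\R^3\times S^2}\big(f'f'_*-ff_*\big)B\dd v_*\dd\omega .
\]
Here $\dd\omega$ is the uniform probability measure on $S^2$, and $f_*$, $f'$,
$f'_*$ are the values of $f(t,x,\cdot)$ at $v_*$ and at
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\omega,\qquad
v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\omega .
\]
We treat hard potentials with angular cut-off,
$B=|v-v_*|^\gamma b(\cos\theta)$ with $0<\gamma<1$; see Assumption~\ref{CK}.

For large data, the bounds on mass, energy and entropy do not make the quadratic
term in \eqref{IBE} integrable. This led DiPerna and Lions \cite{DL89} to
renormalised solutions. Global solutions of the equation itself, in the sense of
distributions, are known near Maxwellians \cite{Uka74,GMM17,DHWY17}, near vacuum
\cite{IS84} and near spatially homogeneous states \cite{AEP87}. In one space
dimension they are known for large data \cite{Cer05,BCP06}, and Zhu \cite{Zhu26}
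recently proved global well-posedness for hard spheres in that setting. In three
dimensions, renormalised solutions for hard spheres can fail to be unique
\cite{OAI26}, and singularity formation for very hard potentials is studied in
\cite{JSWZZ26}. To our knowledge, the existence of global distributional solutions
for general large data in three dimensions has remained open for all the standard
kernels, even for smooth data.
\medskip

The same difficulty stands in the way of a variational treatment of \eqref{IBE}.
Erbar and He \cite{EH25a} characterised the solutions of a fuzzy Boltzmann
equation, in which collisions are delocalised, as the zeros of a functional built
on the GENERIC structure. Their framework uses a finite collision rate and the
entropy identity. In \cite{EH25b} they showed that fuzzy solutions converge, along
a subsequence, to a renormalised solution of the Boltzmann equation. Neither of the
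two properties is known to survive this limit. It is thus natural to ask whether a
large initial value has any global solution with these properties. In this article
we show that it does. The price is that energy is not conserved.

\subsection{Solutions with increasing energy}
Wennberg \cite{Wen99} and Lu and Wennberg \cite{LW02} discovered that the
homogeneous equation with hard potentials has solutions whose energy increases. The
energy enters from $|v|=\infty$ and carries no mass. Such solutions are usually
viewed as a pathology. We use them as a tool, on the basis of two observations.

First, consider fast particles colliding with a gas of density $\rho$ at rest. For
the distribution $|v|^{-5-\gamma}$, gain and loss cancel exactly, and energy flows
at a constant rate from large to small speeds. Such spectra are familiar from the
theory of energy cascades, see for example \cite{BM05}. Since gain and loss are both
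proportional to $\rho$, \emph{the same} power law is stationary at every point,
however much $\rho$ varies. A tail of this form can therefore be switched on and
off inside an exact solution of \eqref{IBE}.

Second, the mean free path at speed $V$ is of order $V^{1-\gamma}$. Since
$\gamma<1$, a very fast particle crosses the torus many times between two
collisions. If enough energy is injected, the whole gas is knocked to high speeds
before its own dynamics has had time to act. It then becomes nearly homogeneous and
relaxes to equilibrium.

\subsection{Main results}
We write $\la v=(1+|v|^2)^{1/2}$ and
\[
\|f\|_k=\int_{\R^3}\sup_{x\in\T^3}|f(x,v)|\,\la v^k\dd v .
\]
The entropy and the entropy dissipation are
\[
\cH(f)=\int f\log f\dd x\dd v,\qquad
\cD(f)=\frac14\int B\,(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}\dd x\dd v\dd v_*\dd\omega .
\]
We call $f_0\in C(\T^3\times\R^3)$ \emph{admissible} if $f_0\not\equiv0$ and
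$0\le f_0\le Re^{-\beta\la v^2}$ for some $R,\beta>0$. No smallness is required,
and vacuum is allowed.

\begin{theorem}\label{thm:main}
Let $B$ satisfy Assumption~\ref{CK}, let $f_0$ be admissible and let $\tau>0$.
Then \eqref{IBE} has a solution $f\in C([0,\infty)\times\T^3\times\R^3)$ with
initial value $f_0$ and the following properties.
\begin{enumerate}
\item We have $\sup_t\|f_t\|_2<\infty$, and $0\le f\le C_T\la v^{-5-\gamma}$ on
$[0,T]$ for every $T$. The gain and loss terms are continuous, and integrable on
bounded time intervals. The equation holds along every characteristic and in the
sense of distributions.
\item Mass and momentum are conserved locally, and
\begin{equation}\label{EI}
\cH(f_t)+\int_0^t\cD(f_s)\dd s=\cH(f_0)\quad\forall t\ge0 .
\end{equation}
\item There are $0<t_0<t_1<\tau$ such that the total energy equals its initial
value on $[0,t_0]$ and a larger constant $E$ on $[t_1,\infty)$. The constant $E$
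can be taken arbitrarily large.
\item We have $\|f_t-M\|_2\le Ce^{-\lambda t}$ for a Maxwellian $M$ and some
$\lambda>0$.
\end{enumerate}
\end{theorem}

The theorem can be applied at any time at which a classical solution is still
continuous with Gaussian decay. Hence every such solution has a global
continuation, whether or not its energy-conserving continuation blows up. In spirit
this is close to Wiedemann's theorem \cite{Wie11} that the incompressible Euler
equations have global weak solutions for all data if the energy may jump. The
method is unrelated, and our solutions are continuous.

If the fast particles are put into the initial value, no anomaly is needed.

\begin{theorem}\label{thm:dense}
Let $B$ satisfy Assumption~\ref{CK}. Let $f_0$ be admissible with
$\int f_0\dd v>0$ on $\T^3$, and let $g_0=g_0(v)$ be admissible. For all large
$n\in\N$ and $\eps=n^{-1/(1-\gamma)}$, the initial value
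$f_0(x,v)+\eps^3g_0(\eps v)$ has a global continuous solution which satisfies (1),
(2) and (4) above and conserves energy. In particular, the initial values with such
a solution are dense in the positive cone of $L^1(\T^3\times\R^3)$, and every
admissible function is a limit of them in $L^1\cap L^\infty$.
\end{theorem}

\begin{remark}
We state what is not proved.
\begin{itemize}
\item The solutions of Theorem~\ref{thm:main} violate the energy inequality, so
they are not limits of energy-conserving fuzzy solutions starting from $f_0$.
Global weak solutions with non-increasing energy, and the identity \eqref{EI} for
the limits in \cite{EH25b}, remain open for general large data.
\item The cascade needs $\gamma>0$, and the growth of the mean free path needs
$\gamma<1$. Maxwell molecules and hard spheres are not covered. We also use the
torus, since in the whole space the fast particles would escape.
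\end{itemize}
\end{remark}

The article is organised as follows. In Section~\ref{sec:pre} we define solutions
and bound the gain term. In Section~\ref{sec:inj} we construct the influx of
energy. In Section~\ref{sec:global} we show that the resulting state evolves
globally, and we prove the main results. That section follows the strategy of
Arkeryd, Esposito and Pulvirenti \cite{AEP87}, namely comparison with a homogeneous
solution followed by perturbation theory near equilibrium. Here, however, the data
are far from homogeneous. Appendix~\ref{app} contains a linear decay estimate.

\section{Definitions and a priori results}\label{sec:pre}

\subsection{Definition of solutions}

\begin{assumption}\label{CK}
Let $0<\gamma<1$ and $B=|v-v_*|^\gamma b(\cos\theta)$, where
$\cos\theta=\omega\cdot(v-v_*)/|v-v_*|$. The function $b$ is even and measurable,
$0<b_0\le b\le b_1$, and $\int_{S^2}b\dd\omega=1$.
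\end{assumption}

These kernels belong to the class considered in \cite{EH25b}. We write
$Q(f,f)=Q^+(f,f)-fL(f)$, where
\[
Q^+(f,g)=\int Bf'g'_*\dd v_*\dd\omega,\qquad L(f)=\int|v-v_*|^\gamma f_*\dd v_* .
\]
The form $Q^+$ is symmetric since $b$ is even. With $\rho(f)=\int f\dd v$, we have
\begin{equation}\label{L}
\big|L(f)-\rho(f)|v|^\gamma\big|\le\int|v_*|^\gamma|f_*|\dd v_* .
\end{equation}

Throughout, $n\in\N$ and $\eps=n^{-1/(1-\gamma)}$, so that $n\eps=\eps^\gamma$. We
set $F^\eps(x,v)=\eps^{-3}F(x,v/\eps)$. A function $F$ solves \eqref{IBE} if and
only if $f_t=(F_{\eps^\gamma t})^\eps$ solves
\begin{equation}\label{SBE}
\cT f=Q(f,f),\qquad \cT=\partial_t+n\,v\cdot\nabla_x .
\end{equation}

For a compact interval $I$, let $X_k(I)$ be the Bochner space
$L^1(\R^3,\la v^k\dd v;C(I\times\T^3))$. Linear equations $(\cT+\nu)u=S$ are always
solved by Duhamel's formula along characteristics. This formula gives a comparison
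principle for $\Psi=\Psi(t,v)\ge0$:
\begin{equation}\label{comp}
|u_0|\le\Psi_0\ \text{ and }\ |S|\le(\partial_t+\nu)\Psi
\quad\Longrightarrow\quad|u|\le\Psi .
\end{equation}

\begin{definition}
Given a non-negative initial value and $f\ge0$, let $\Phi(f)\ge0$ be the solution
$u$ of $(\cT+L(f))u=Q^+(f,f)$ with that initial value. A \emph{solution} of
\eqref{SBE} on $I$ is a non-negative fixed point of $\Phi$ in $X_2(I)$.
\end{definition}

For a solution, gain and loss lie in $X_0(I)$, so \eqref{SBE} holds in the sense of
distributions. A bar denotes the mean over $\T^3$.

\begin{lemma}\label{lem:Weyl}
Fix $v$ with rationally independent components, and let $n\to\infty$.
\begin{enumerate}
\item If $\phi\in L^1(0,T;C(\T^3))$, then, uniformly in $s,t,x$,
\[
\int_s^t\phi(\tau,x-n(t-\tau)v)\dd\tau\to\int_s^t\bar\phi(\tau)\dd\tau .
\]
\item Let $\nu,S\in C([0,T]\times\T^3)$ and let $\nu^n\to\nu$ uniformly. Then the
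solution of $(\cT+\nu^n)u=S$, $u_0=0$, converges uniformly to the solution of
$\dot u+\bar\nu u=\bar S$, $u_0=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By density it suffices to check (1) for
$\phi=\mathbf 1_{[a,b]}(\tau)e^{2\pi i\xi\cdot x}$ with $\xi\neq0$, where the
integral is $O(1/(n|\xi\cdot v|))$. By (1), the exponential factor in Duhamel's
formula converges uniformly to $P(s)/P(t)$, with $P(t)=\exp\int_0^t\bar\nu$.
Applying (1) to $PS$ gives (2).
\end{proof}

\subsection{Bounds on the gain term}
We use Carleman's representation \cite{Car57}. It reads
$Q^+(f,g)=\int f(p)\,Q^+(\delta_p,g)\dd p$, where
\begin{equation}\label{Carl}
Q^+(\delta_p,g)(v)=\frac1{\pi|v-p|}\int_{E(v,p)}g(q)\,|q-p|^{\gamma-1}\,
b\Big(1-\frac{2|v-p|^2}{|q-p|^2}\Big)\dd q
\end{equation}
and $E(v,p)$ is the plane through $v$ orthogonal to $v-p$. Polar coordinates in
this plane give, for $k>1+\gamma$,
\begin{equation}\label{power}
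2Q^+(\delta_p,|\cdot-p|^{-k})(v)=\lambda_k|v-p|^{\gamma-k},\qquad
\lambda_k=2\int_0^1u^{\frac{k-\gamma-3}2}\,b(1-2u)\dd u .
\end{equation}
Let $\alpha=5+\gamma$. Since $b$ is even, $\lambda_\alpha=1$, and hence
$\lambda_{\alpha+\gamma}<1$. We fix the weights
\[
G=\la v^{-\alpha},\qquad w=|v|^{-1}\la v^{1-\alpha-\gamma},\qquad
\text{so that}\quad G\le\la v^\gamma w .
\]

For a given $v$, we write $f^<=f\mathbf 1_{\{|\cdot|\le|v|/2\}}$ and $f^>=f-f^<$.
Conservation of energy gives $|p|^2+|q|^2\ge|v|^2$ for $q\in E(v,p)$. Thus, at the
point $v$,
\begin{equation}\label{split}
Q^+(f,f)=2Q^+(f^<,f)+Q^+(f^>,f^>),\qquad |L(f^>)|\le3\int|p|^\gamma|f|\dd p .
\end{equation}

\begin{lemma}\label{lem:gain}
Let $(W,k)$ be $(G,\alpha)$ or $(w,\alpha+\gamma)$.
\begin{enumerate}
\item If $|v|\ge1$ and $|p|\le|v|/2$, then
\[
\big|2Q^+(\delta_p,W)(v)-\lambda_k|v-p|^\gamma W(v)\big|\le C\la p\,W(v).
\]
\item If $f,g\ge0$, then
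$Q^+(f,g)\le b_1\big(\|f\|_{L^\infty}L(g)+\|g\|_{L^\infty}L(f)\big)$.
\item We have $Q^+(\delta_p,W)(v)\le C|v-p|^{-1}$ for all $v$ and $p$. If $A\ge0$
is radial, then $Q^+(A,W)(v)\le C\|A\|_{L^1}|v|^{-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) On $E(v,p)$ we have $|q|\ge\frac{\sqrt3}2|v|\ge\sqrt3|p|$. Hence
$W(q)=|q-p|^{-k}(1+O(\la p/|v|))$ there, in particular at $q=v$. By \eqref{power},
the left-hand side is at most $C\la p|v|^{\gamma-1-k}$.

(2) In the region $|q-v|\le|p-v|$, the integral in \eqref{Carl} runs over a disc of
radius $|v-p|$, on which $|q-p|^{\gamma-1}\le|v-p|^{\gamma-1}$. This contributes at
most $b_1\|g\|_{L^\infty}L(f)$. The other region is symmetric.

(3) We have $W(q)|q-p|^{\gamma-1}\le\la q^{-4}(|q|^{\gamma-2}+|q-p|^{\gamma-2})$,
and the integrals of this function over planes are uniformly bounded. The second
claim follows from Newton's theorem.
\end{proof}

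The next lemma contains the cancellation behind the construction. We set
\[
\cR(F)=2Q^+(F,G)-G\,L(F).
\]

\begin{lemma}\label{lem:cancel}
Let $A\ge0$ be radial. With constants depending only on $B$ and on a bound for
$\int\la v^6A\dd v$, the following hold.
\begin{enumerate}
\item $Q^+(w,w)+|Q(G,G)|\le C\la v^\gamma w$.
\item $|\cR(F)|\le C\la v^\gamma w$ if $|F|\le w$ or $|F|\le A$.
\item $2Q^+(F,w)\le\big(\lambda_{\alpha+\gamma}\rho(F)|v|^\gamma+C\big)w$ if
$0\le F\le A$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $|v|\le1$, all left-hand sides are at most $C/|v|$ by
Lemma~\ref{lem:gain}(3). Let $|v|\ge1$. Since $\lambda_\alpha=1$,
Lemma~\ref{lem:gain}(1) gives
\begin{equation}\label{Rlow}
|\cR(F^<)|\le C\,G\int\la p|F|\dd p .
\end{equation}
By \eqref{split}, $Q(G,G)=\cR(G^<)+Q^+(G^>,G^>)-GL(G^>)$. Each of these terms is at
most $CG$, by \eqref{Rlow}, Lemma~\ref{lem:gain}(2) and \eqref{split}. The bound on
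$Q^+(w,w)$ follows from \eqref{split} and Lemma~\ref{lem:gain}(1) and (2).

For (2), it remains to bound $Q^+(|F^>|,G)$. If $|F|\le w$, this is at most
$Q^+(G^<,w)+Q^+(w^>,G^>)\le C\la v^\gamma w$. If $|F|\le A$, we use
Lemma~\ref{lem:gain}(3), which for $W\in\{G,w\}$ gives
\[
Q^+(A^>,W)\le C|v|^{-1}\|A^>\|_{L^1}\le C|v|^{-7}\le Cw .
\]
The last estimate, Lemma~\ref{lem:gain}(1) and \eqref{L} also give (3).
\end{proof}

We need the following form of Povzner's inequality, which holds for measures as
well.

\begin{lemma}\label{lem:Pov}
For $k\ge2$,
\[
\|Q^+(f,g)\|_k\le\frac{2b_1}k\big(\|f\|_{k+\gamma}\|g\|_0+\|f\|_0\|g\|_{k+\gamma}\big)
+C_k\|f\|_k\|g\|_k .
\]
\end{lemma}
\begin{proof}
Let $e=|v|^2+|v_*|^2$. Under $\dd\omega$, the variable $|v'|^2$ is uniformly
distributed on a subinterval of $[0,e]$ centred at $e/2$. By convexity,
\[
\int\la{v'}^k\dd\omega\le\int_0^1(1+ue)^{k/2}\dd u
\le\frac2k\,e^{k/2}+C_k(1+e)^{k/2-1}.
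\]
Moreover,
$|v-v_*|^\gamma e^{k/2}\le|v|^{k+\gamma}+|v_*|^{k+\gamma}+C_k\la v^k\la{v_*}^k$.
We insert these bounds in the weak form of $Q^+(\sup_x|f|,\sup_x|g|)$.
\end{proof}

\begin{lemma}\label{lem:cold}
Let $\tilde a^n\to\tilde a$ in $X_{k+\gamma}(I)$ as $n\to\infty$, and let
$a^n=(\tilde a^n)^\eps$. For $g\in X_{k+\gamma}(I)$, we have in $X_k(I)$
\[
Q^+(a^n,g)\to\rho(\tilde a)\,Q^+(\delta_0,g),\qquad
g\,L(a^n)\to\rho(\tilde a)|v|^\gamma g .
\]
\end{lemma}
\begin{proof}
We have $Q^+(a^n,g)=\int\tilde a^n(u)\,Q^+(\delta_{\eps u},g)\dd u$. By translation
invariance of $Q^+$ and continuity of translations, $p\mapsto Q^+(\delta_p,g)$ is
continuous with values in $X_k(I)$. Its norm is at most $C\la p^{k+\gamma}$, so
dominated convergence applies. The second claim follows from \eqref{L}.
\end{proof}

\subsection{Properties of bounded solutions}
Pointwise comparisons of gain and loss go back to Carleman \cite{Car57}; see
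\cite[Lemma 4.1]{Zhu26} for a recent version. We need one at the critical exponent
$\alpha$.

\begin{lemma}\label{lem:barrier}
If $0\le f\le RG$ and $\int\la vf\dd v\le m$, then
\begin{equation}\label{barrier}
Q^+(f,f)\le R\,\big(L(f)+Cm\big)G .
\end{equation}
Consequently, suppose that the iterates $\Phi^j(f^{(0)})$ are bounded in $X_1(I)$
and converge in $X_0(I)$. If $f^{(0)}$ and the initial value are bounded by
multiples of $G$, then so is the limit.
\end{lemma}
\begin{proof}
For $|v|\le1$, \eqref{barrier} follows from Lemma~\ref{lem:gain}(2). For $|v|\ge1$
it follows from \eqref{split}, \eqref{Rlow} and Lemma~\ref{lem:gain}(2). By
\eqref{barrier} and \eqref{comp}, a bound $Re^{Cmt}G$ passes from each iterate to
the next.
\end{proof}

\begin{proposition}\label{prop:bdd}
Let $f\le CG$ be a solution on $I$ with continuous initial value. Then $f$,
$Q^+(f,f)$ and $L(f)$ are continuous in $(t,x,v)$. Mass and momentum are conserved
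locally, and the entropy identity holds.
\end{proposition}
\begin{proof}
Choose continuous, compactly supported $f_j$ with $|f_j|\le CG$ and $f_j\to f$ in
$X_0(I)$, and let $d_j=\sup_{t,x}|f-f_j|$. By Lemma~\ref{lem:gain}(3),
\[
|Q^+(f,f)-Q^+(f_j,f_j)|\le C\int\frac{d_j(p)}{|v-p|}\dd p\to0\quad\text{uniformly},
\]
because the $d_j$ are uniformly bounded and tend to $0$ in $L^1$. Thus $Q^+(f,f)$
is continuous. So is $L(f)$, and by Duhamel's formula so is $f$.

By \eqref{barrier}, gain and loss are at most $C\la v^{-5}$. Hence they are
integrable against $\la v$, which gives the conservation laws. For $\eta>0$,
integration along characteristics gives
\[
\cH(f_t+\eta G)-\cH(f_0+\eta G)=\int_0^t\!\int\big(Q^+(f,f)-fL(f)\big)\log(f+\eta G).
\]
As $\eta\downarrow0$, the left-hand side and the loss term converge by dominated
convergence, and the gain term by monotone convergence. Therefore $Q^+(f,f)\log f$
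and $fL(f)\log f$ are both integrable. The usual symmetrisation is then justified,
and gives \eqref{EI}.
\end{proof}

\section{Injection of energy}\label{sec:inj}

In this section we prove the following result. It says that, in a very short time,
an exact solution can convert part of the gas into a fast and almost homogeneous
population.

\begin{theorem}\label{thm:inj}
Let $F_0$ be admissible with $\rho_0=\rho(F_0)>0$ on $\T^3$. There are $\kappa_*>0$
and a function $g_*=g_*(v)\ge0$, non-zero and with all moments finite, with the
following property. For large $n$, equation \eqref{SBE} has a solution
$f^n\le C_nG$ on $[0,2]$ with initial value $F_0^\eps$, whose energy is constant on
$[1,2]$, and
\begin{equation}\label{handoff}
\|f^n_2-\kappa_*F_0^\eps-g_*\|_k\to0\quad\text{as }n\to\infty,\quad\text{for every }k .
\end{equation}
\end{theorem}

\subsection{Construction of the solution}
We look for $f=a+g$, where $a$ is slow and $g$ is fast. Given $(a,g)$, we define
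$(\hat a,\hat g)$ by
\begin{equation}\label{system}
\begin{aligned}
(\cT+L(f))\hat a&=Q^+(a,a), & \hat a|_{t=0}&=F_0^\eps,\\
(\cT+L(f))\hat g&=Q^+(g,g)+2Q^+(a,g),\qquad & \hat g|_{t=0}&=0 .
\end{aligned}
\end{equation}
Then $\hat a+\hat g=\Phi(f)$. The usual solution has $g=0$. We find another fixed
point by prescribing the tail of $g$.

Fix $J\in C^1_c((0,1))$ with $J\ge0$ and $J\not\equiv0$. For a small $\mu>0$, we
write $g=\mu J(t)G+r$, and similarly for $\hat g$. Subtracting
$(\cT+L(f))(\mu JG)$ from the second equation gives $\hat r|_{t=0}=0$ and
\begin{equation}\label{eq:r}
\begin{aligned}
(\cT+L(f))\hat r={}&-\mu J'G+\mu J\,\cR(a+r)+\mu^2J^2Q(G,G)\\
&+2Q^+(a,r)+Q^+(r,r).
\end{aligned}
\end{equation}

Let $F_0\le Re^{-\beta\la v^2}$ and set
\[
\underline\rho=\tfrac12\min\rho_0,\quad\lambda=\lambda_{\alpha+\gamma}<1,\quad
\vartheta=\tfrac12(1+\lambda),\quad c=\tfrac14(1-\lambda)\underline\rho .
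\]
On $[0,2]$ we use the weights
\[
A=\eps^{-3}e^{-\beta(1-t/4)\la{v/\eps}^2},\qquad
\chi=e^{-c(t-1)_+|v|^\gamma},\qquad\Psi=e^{\Lambda t}\chi w ,
\]
and the norms $[a]=\|a/A\|_{L^\infty}$ and $[r]=\|r/\Psi\|_{L^\infty}$. Let $\cK$
be the set of pairs of non-negative functions $a,g\in X_0([0,2])$ with
\[
[a]\le R,\qquad\rho(a)\ge\underline\rho,\qquad[r]\le R_1\mu .
\]
It is complete for these norms and contains $(F_0^\eps,\mu JG)$.

\begin{lemma}\label{lem:fix}
There are $\Lambda,R_1,\mu>0$ such that, for all large $n$, the map \eqref{system}
is a contraction of $\cK$ for the norm $\sqrt\mu\,[a]+[r]$, with a constant
independent of $n$.
\end{lemma}
\begin{proof}
We assume $\mu\le1$ and $R_1\mu\le1$. Constants $C$ do not depend on $n$ or $\mu$.

\emph{Step 1: the leading term.} We have $|v|^\gamma\le|p|^\gamma+|q|^\gamma$ for
$q\in E(v,p)$. Therefore
\[
Q^+(a,\chi w)\le\chi\,Q^+(a/\chi,w),\qquad Q^+(\chi w,\chi w)\le\chi\,Q^+(w,w).
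\]
The function $A/\chi$ is radial, and its moments are bounded uniformly in $\eps$.
Also $\rho(a/\chi)\le\rho(a)+C\eps^\gamma$. Lemma~\ref{lem:cancel}(3) and \eqref{L}
give
\begin{gather*}
2Q^+(a,\Psi)\le\big((\lambda\rho(a)+C\eps^\gamma)|v|^\gamma+C\big)\Psi,\\
(\partial_t+L(f))\Psi\ge N\Psi,\qquad N=\Lambda-C+(\rho(a)-c)|v|^\gamma ,
\end{gather*}
with $C$ independent of $\Lambda$. Since
$\vartheta(\rho(a)-c)-\lambda\rho(a)\ge c$, we can fix $\Lambda$ such that, for
large $n$,
\begin{equation}\label{lead}
2Q^+(a,\Psi)\le\vartheta N\Psi,\qquad\la v^\gamma\le CN .
\end{equation}
From now on, constants may depend on $\Lambda$.

\emph{Step 2: invariance.} The functions $\hat a$ and $\hat g$ are non-negative by
\eqref{system}. We have $\chi=1$ on the support of $J$. By Lemma~\ref{lem:cancel}
and \eqref{lead}, the right-hand side of \eqref{eq:r} is at most
$(\vartheta[r]+C\mu+C[r]^2)N\Psi$ in absolute value. By \eqref{comp},
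\[
[\hat r]\le\vartheta[r]+C\mu+C[r]^2 .
\]
With $R_1=2C/(1-\vartheta)$ and $\mu$ small, this gives $[\hat r]\le R_1\mu$.

Since $A$ is a Maxwellian in $v$,
\begin{equation}\label{A}
Q^+(A,A)=AL(A)\le C\eps^\gamma\la{v/\eps}^\gamma A,\qquad
\partial_tA=\tfrac\beta4\la{v/\eps}^2A .
\end{equation}
Thus \eqref{comp} gives $[\hat a]\le R$ for large $n$. Finally,
$L(f)\le C(\eps^\gamma+\mu)\la{v/\eps}^\gamma$. Dropping the gain term, we obtain
\[
\rho(\hat a)(t,x)\ge\int F_0(x-\eps^\gamma tu,u)\,
e^{-C(\eps^\gamma+\mu)\la u^\gamma}\dd u .
\]
The right-hand side tends to $\rho_0(x)$ uniformly as $\eps,\mu\to0$. Hence
$\rho(\hat a)\ge\underline\rho$ for small $\mu$ and large $n$.

\emph{Step 3: contraction.} Take two elements of $\cK$ and denote differences by
$\Delta$. Then
\begin{align*}
(\cT+L(f_1))\Delta\hat a={}&Q^+(\Delta a,a_1+a_2)-\hat a_2L(\Delta f),\\
(\cT+L(f_1))\Delta\hat r={}&2Q^+(a_1,\Delta r)+\mu J\,\cR(\Delta f)
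+2Q^+(\Delta a,r_2)\\
&+Q^+(\Delta r,r_1+r_2)-\hat r_2L(\Delta f),
\end{align*}
where $\Delta f=\Delta a+\Delta r$ and
\[
|L(\Delta f)|\le C\eps^\gamma\la{v/\eps}^\gamma[\Delta a]+C\la v^\gamma[\Delta r].
\]
We use \eqref{A} in the first equation, and Lemma~\ref{lem:cancel} and \eqref{lead}
in the second. By \eqref{comp},
\[
[\Delta\hat a]\le C\eps^\gamma[\Delta a]+C[\Delta r],\qquad
[\Delta\hat r]\le(\vartheta+C\mu)[\Delta r]+C\mu[\Delta a].
\]
The claim follows for small $\mu$ and large $n$.
\end{proof}

We fix this $\mu$. Let $(a^n,g^n)$ be the fixed point, and let $(a^n_j,g^n_j)$ be
the iterates starting from $(F_0^\eps,\mu JG)$. Then $f^n=a^n+g^n$ is a solution,
and $f^n\le C_nG$ by Lemma~\ref{lem:barrier}. On $[1,2]$ we have $J=0$, so
$f^n\le RA+Cw$. The moment of order $2+\gamma$ is then bounded, and energy is
conserved there.

\subsection{Passing to the limit}

\begin{lemma}\label{lem:limit}
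For every $j$ there are $\kappa_j\in C([0,2])$ and $g_j=g_j(t,v)$, independent of
$x$ and $n$, such that
\[
a^n_j-\kappa_jF_0^\eps\to0\quad\text{and}\quad g^n_j\to g_j
\quad\text{in }X_0([0,2])\text{ as }n\to\infty .
\]
\end{lemma}
\begin{proof}
The case $j=0$ is clear. Assume the claim for $j$, and write
$a^n_j=(\tilde a^n_j)^\eps$ and $f^n_j=a^n_j+g^n_j$. By the bounds defining $\cK$,
we have $\tilde a^n_j\to\kappa_jF_0$ in every $X_k$, and $g^n_j\to g_j$ in $X_2$.
Hence, for each $v$ and uniformly in $(t,x)$,
\[
L(f^n_j)\to\kappa_j(t)\rho_0(x)|v|^\gamma+L(g_j).
\]
By Lemma~\ref{lem:cold}, the source in the equation for $g^n_{j+1}$ converges in
$X_0$ to
\[
Q^+(g_j,g_j)+2\kappa_j(t)\rho_0(x)Q^+(\delta_0,g_j).
\]
Since $L(f^n_j)\ge0$, replacing the source by this limit changes $g^n_{j+1}$ by
$o(1)$ in $X_0$. We then apply Lemma~\ref{lem:Weyl}(2) for almost every $v$. By
dominated convergence, $g^n_{j+1}$ converges in $X_0$ to a function independent of
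$x$.

In the variable $u=v/\eps$, the first equation in \eqref{system} reads
\[
\big(\partial_t+\eps^\gamma u\cdot\nabla_x+L(f^n_j)(\eps u)\big)\tilde a^n_{j+1}
=\eps^\gamma Q^+(\tilde a^n_j,\tilde a^n_j).
\]
For each $u$, we have $L(f^n_j)(\eps u)\to L(g_j)(0)$ uniformly in $(t,x)$. Since
$F_0$ is continuous, Duhamel's formula gives
$\tilde a^n_{j+1}\to\kappa_{j+1}F_0$, where
$\kappa_{j+1}(t)=\exp(-\int_0^tL(g_j)(0)\dd s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inj}]
Only \eqref{handoff} remains to be shown. By Lemma~\ref{lem:fix}, the iterates
converge in $X_0$ as $j\to\infty$, uniformly in $n$. Hence $(\kappa_j,g_j)$
converges to some $(\kappa,g)$, and Lemma~\ref{lem:limit} holds for the fixed point
as well. Set $\kappa_*=\kappa(2)$ and $g_*=g(2,\cdot)$. The $L(g_j)(0)$ are
uniformly bounded, so $\kappa_*>0$. At $t=2$ we have $a^n\le RA$ and
$g^n\le Cwe^{-c|v|^\gamma}$. This upgrades the convergence to every norm
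$\|\cdot\|_k$.

To see that $g_*\not\equiv0$, choose $s$ with $J(s)>0$. Then
$g^n_s\ge\mu(J(s)G-Cw)$, which is positive for large $|v|$. Since
$L(f^n)\le C\la v^\gamma$, Duhamel's formula gives
$g_*\ge\mu e^{-C\la v^\gamma}(J(s)G-Cw)_+$.
\end{proof}

\section{Global existence results}\label{sec:global}

In this section we show that states of the form \eqref{handoff} evolve globally.

\begin{theorem}\label{thm:global}
Let $F_0$ be admissible with $\rho_0=\rho(F_0)>0$ on $\T^3$. Let $g_*(v)\ge0$ be
non-zero with all moments finite. Let $0\le f^n_{\rm in}\le C_nG$ be continuous in
$x$, and assume that
\[
\|f^n_{\rm in}-F_0^\eps-g_*\|_k\to0\quad\text{for every }k .
\]
Then, for large $n$, equation \eqref{SBE} has a global solution $f^n$ with initial
value $f^n_{\rm in}$. It is bounded by a multiple of $G$ on bounded time intervals,
conserves energy, and converges exponentially in $\|\cdot\|_2$ to a Maxwellian.
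\end{theorem}

\subsection{Perturbation of approximate solutions}
Let $0<\underline\rho\le\overline\rho$ and
\begin{equation}\label{k}
k\ge64\,b_1(\overline\rho+1)/\underline\rho .
\end{equation}
For $\Lambda>0$ and a function $h$ on $[0,T]\times\T^3\times\R^3$, set
$h^*(t,v)=e^{-\Lambda t}\sup_x|h|$ and
\[
\tn h=\int\Big(\sup_th^*+\tfrac12\big(\Lambda+\underline\rho\la v^\gamma\big)
\int_0^Th^*\dd t\Big)\la v^k\dd v .
\]

\begin{lemma}\label{lem:pert}
Given $K,T>0$, there are $\Lambda,\eta>0$, independent of $n$, with the following
property. Let $F\in X_k([0,T])$ be non-negative with
\[
\rho(F)\ge\underline\rho,\qquad\|F_t\|_0\le\overline\rho,\qquad
\|F_t\|_{k+\gamma}\le K .
\]
Consider an initial value bounded by a multiple of $G$, for which
$\tn{\Phi(F)-F}\le\eta$. Then \eqref{SBE} has a solution $f$ on $[0,T]$ with this
initial value. It is bounded by a multiple of $G$, and
$\tn{f-F}\le2\tn{\Phi(F)-F}$.
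\end{lemma}
\begin{proof}
Let $\mathcal B=\{f\ge0:\tn{f-F}\le2\eta\}$, and assume that
$2\eta e^{\Lambda T}\le\min(1,\underline\rho/2)$. For $f\in\mathcal B$, \eqref{L}
gives $L(f)\ge\frac12\underline\rho\la v^\gamma-C$, with $C$ independent of
$\Lambda$. For large $\Lambda$ we thus have
$\Lambda+L(f)\ge\frac12(\Lambda+\underline\rho\la v^\gamma)$. By Duhamel's formula,
the solution of $(\cT+L(f))u=S$ satisfies
\begin{equation}\label{lin}
\tn u\le2\|u_0\|_k+2\int_0^Te^{-\Lambda t}\|S_t\|_k\dd t .
\end{equation}

Let $f_1,f_2,\Phi(f_2)\in\mathcal B$ and $h=f_1-f_2$. Then $u=\Phi(f_1)-\Phi(f_2)$
vanishes initially and solves $(\cT+L(f_1))u=S$ with
$S=Q^+(h,f_1+f_2)-\Phi(f_2)L(h)$. By Lemma~\ref{lem:Pov},
\[
\|S\|_k\le\frac{4b_1(\overline\rho+1)}k\|h\|_{k+\gamma}
+C\|h\|_k\Big(K+\sum_{\phi}\|\phi-F\|_{k+\gamma}\Big),
\]
where $\phi$ runs over $f_1$, $f_2$ and $\Phi(f_2)$. By \eqref{lin} and \eqref{k},
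\[
\tn u\le\Big(\frac14+\frac{CK}\Lambda+C\eta e^{\Lambda T}\Big)\tn h\le\frac12\tn h ,
\]
if we first choose $\Lambda$ large and then $\eta$ small. The choice $f_2=F$ shows
that $\Phi(\mathcal B)\subset\mathcal B$. Hence $\Phi$ is a contraction of
$\mathcal B$, which gives $f$ and the estimate. For large $R$ we have
$\min(F,RG)\in\mathcal B$. Starting the iteration there, we obtain the pointwise
bound from Lemma~\ref{lem:barrier}.
\end{proof}

\subsection{Convergence to a homogeneous solution}
We recall the following result, in which $\|\cdot\|_k$ is the weighted total
variation norm.

\begin{theorem}[\cite{LM12,LM15}]\label{thm:LM}
Let $B$ satisfy Assumption~\ref{CK}. Let $\Gamma_0$ be a finite positive measure on
$\R^3$ with all moments finite, not concentrated at one point. Then
$\partial_t\Gamma=Q(\Gamma,\Gamma)$ has a unique solution conserving mass, momentum
and energy. It is $C^1$ in time in total variation, all its moments are bounded
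uniformly in time, and it converges in total variation to the Maxwellian $M$ with
the same mass, momentum and energy.
\end{theorem}

By interpolation and the equation, the regularity and the convergence hold in every
norm $\|\cdot\|_k$. We take $\Gamma_0=\bar\rho_0\delta_0+g_*$, and denote its mass
by $m$.

\begin{lemma}\label{lem:hom}
We have $\Gamma_t=\kappa(t)\bar\rho_0\delta_0+g_t$ with $g_t\in L^1(\R^3)$ and
$\kappa(0)=1$, and
\[
\dot\kappa=-\kappa L(g)(0),\qquad
\partial_tg=Q(g,g)+\kappa\bar\rho_0\,\cL_0g,\qquad
\cL_0g=2Q^+(\delta_0,g)-|v|^\gamma g .
\]
Moreover, $\kappa(t)\to0$ and $\|g_t-M\|_k\to0$ as $t\to\infty$, for every $k$.
\end{lemma}
\begin{proof}
Let $\Sigma_t$ be the singular part of $\Gamma_t$ away from the origin. The gain
term has no atoms, and $Q^+(\delta_0,\delta_0)=0$. By \eqref{Carl}, the gain term
is absolutely continuous as soon as one argument is. Hence
$\partial_t\Sigma+L(\Gamma)\Sigma\le2Q^+(\Sigma,\Gamma)$. For $k\ge4b_1$,
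Lemma~\ref{lem:Pov} and \eqref{L} give
$\frac{\rm d}{{\rm d}t}\|\Sigma\|_k\le C\|\Sigma\|_k$, so $\Sigma=0$. The equations
are the atomic and absolutely continuous parts of the equation for $\Gamma$. The
limits follow from Theorem~\ref{thm:LM}.
\end{proof}

We now fix
\[
\underline\rho=\frac{m\min\rho_0}{2\bar\rho_0},\qquad\overline\rho=\|F_0\|_0+2m ,
\]
and $k$ as in \eqref{k}. Our approximate solution is
\[
F^n=\kappa(t)\,a^n+g,\qquad a^n(t,x,v)=F_0^\eps(x-ntv,v).
\]

\begin{lemma}\label{lem:approx}
Let $T>0$. For large $n$, equation \eqref{SBE} has a solution $f^n$ on $[0,T]$ with
initial value $f^n_{\rm in}$, bounded by a multiple of $G$. It satisfies
$\sup_{t\le T}\|f^n_t-F^n_t\|_k\to0$.
\end{lemma}
\begin{proof}
We have $a^n=(\tilde a^n)^\eps$, where
$\tilde a^n=F_0(x-\eps^\gamma tu,u)\to F_0$ in every $X_l([0,T])$. In particular,
\[
\rho(F^n)=\kappa\rho_0+\rho(g)+o(1)\ge2\underline\rho-o(1).
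\]
So $F^n$ satisfies the hypotheses of Lemma~\ref{lem:pert} for large $n$, with $K$
independent of $n$. It remains to show that $u=\Phi(F^n)-F^n$ tends to $0$. We have
$\|u_0\|_k\to0$ and, by Lemma~\ref{lem:hom},
\begin{align*}
(\cT+L(F^n))u={}&Q(F^n,F^n)-\cT F^n\\
={}&\kappa^2Q(a^n,a^n)+\kappa a^n\big(L(g)(0)-L(g)\big)\\
&+\kappa\big(2Q^+(a^n,g)-gL(a^n)-\bar\rho_0\cL_0g\big).
\end{align*}
The first two terms are $O(\eps^\gamma)$ in $\|\cdot\|_k$. By Lemma~\ref{lem:cold},
the last one converges in $X_k([0,T])$ to
\[
S=\kappa(t)\big(\rho_0(x)-\bar\rho_0\big)\cL_0g ,
\]
which has mean zero in $x$. Let $\cT z^n=S$ with $z^n|_{t=0}=0$. By
Lemma~\ref{lem:Weyl}(1) and dominated convergence, $z^n\to0$ in
$X_{k+\gamma}([0,T])$. Therefore
\[
(\cT+L(F^n))(u-z^n)=-L(F^n)z^n+o(1)\to0\quad\text{in }X_k([0,T]).
\]
By \eqref{lin}, $\tn u\to0$.
\end{proof}

\subsection{Relaxation to equilibrium}
Let $M_n$ be the Maxwellian with the same mass, momentum and energy as
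$f^n_{\rm in}$. These quantities converge to those of $\Gamma_0$, so
$\|M_n-M\|_l\to0$ for every $l$.

\begin{lemma}\label{lem:relax}
There are $T_0,\eta_0,C>0$ such that the following holds for large $n$. Consider an
initial value $f_0\ge0$, bounded by a multiple of $G$, with the same mass, momentum
and energy as $M_n$ and with $\|f_0-M_n\|_k\le\eta_0$. Then there is a solution on
$[0,T_0]$, bounded by a multiple of $G$, such that
\[
\sup_{t\le T_0}\|f_t-M_n\|_k\le C\|f_0-M_n\|_k,\qquad
\|f_{T_0}-M_n\|_k\le\tfrac12\|f_0-M_n\|_k .
\]
\end{lemma}
\begin{proof}
Choose $T_0$ so that $C_0e^{-\lambda_0T_0}\le\frac14$, with the constants of
Proposition~\ref{prop:lin}. We apply Lemma~\ref{lem:pert} with $F=M_n$. By
\eqref{lin}, $\tn{\Phi(M_n)-M_n}\le2\|f_0-M_n\|_k$. For small $\eta_0$ we obtain a
solution for which $h=f-M_n$ satisfies
\[
\sup_{t\le T_0}\|h_t\|_k+\int_0^{T_0}\|h_t\|_{k+\gamma}\dd t\le C\|h_0\|_k .
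\]
Since $k\ge3$, mass, momentum and energy are conserved, and so they vanish for $h$.
With the notation \eqref{LM}, we have $\cT h=\cL_Mh+S$, where
$S=\cL_{M_n-M}h+Q(h,h)$. By Lemma~\ref{lem:Pov},
\[
\|S\|_k\le C\big(\|M_n-M\|_{k+\gamma}+\|h\|_k\big)\|h\|_{k+\gamma}.
\]
Proposition~\ref{prop:lin} now gives
\[
\|h_{T_0}\|_k\le\big(\tfrac14+C\|M_n-M\|_{k+\gamma}+C\eta_0\big)\|h_0\|_k .
\]
The claim follows for small $\eta_0$ and large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
The norms $\|a^n_t\|_k$ are at most $\|F_0\|_k$. By Lemma~\ref{lem:hom}, we can
choose $T$ such that $\|F^n_T-M\|_k\le\eta_0/2$ for all $n$. For large $n$,
Lemma~\ref{lem:approx} gives a solution on $[0,T]$ with
$\|f^n_T-M_n\|_k\le\eta_0$. It conserves mass, momentum and energy since $k\ge3$.
We then iterate Lemma~\ref{lem:relax}.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
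There is a continuous solution $F$ of \eqref{IBE} with Gaussian decay on some
interval $[0,t_0]$, where $0<t_0<\tau$. This is classical \cite{KS78}: as in
\eqref{A}, the map $\Phi$ is a contraction for the weight
$e^{-(\beta-Kt)\la v^2}$ with $K$ large. This solution conserves energy.

We claim that $\rho(F_{t_0})>0$ on $\T^3$. Let $t>0$, and suppose that
$F(t,x,\cdot)$ is positive on an open ball. By \eqref{Carl}, $Q^+(F,F)(t,x,\cdot)$
is positive on the concentric ball with $\sqrt2$ times the radius. By continuity
and Duhamel's formula, so is $F(t,x,\cdot)$. Iterating, we see that $F(t,x,\cdot)$
either vanishes identically or is positive everywhere. The second case occurs at
some point $(t_0/2,x_0)$. Every $(t_0,x)$ lies on a characteristic through that
point, which proves the claim.

We apply Theorem~\ref{thm:inj} to $F_{t_0}$. Then we apply
Theorem~\ref{thm:global}, with $\kappa_*F_{t_0}$ in place of $F_0$ and with
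$f^n_{\rm in}=f^n_2$. Undoing the scaling and concatenating, we obtain for each
large $n$ a global solution of \eqref{IBE} with initial value $f_0$. The bounds in
(1), and (4), follow from these two theorems. The rest of (1), and (2), follow from
Proposition~\ref{prop:bdd}. The energy is constant after
$t_1=t_0+\eps^\gamma$, and $t_1<\tau$ for large $n$. By \eqref{handoff}, its value
there is
\[
E=\eps^{-2}\Big(\int|v|^2g_*\dd v+o(1)\Big)\to\infty ,
\]
which gives (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
After scaling, the initial value is $f_0^\eps+g_0$. So Theorem~\ref{thm:global} and
Proposition~\ref{prop:bdd} apply. The perturbation $\eps^3g_0(\eps v)$ has mass
$\int g_0$ and supremum $\eps^3\sup g_0$, and both can be made arbitrarily small.
An admissible function acquires a positive density on adding a small Maxwellian,
and admissible functions are dense in the positive cone of $L^1$.
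\end{proof}

\appendix

\section{Linear decay results}\label{app}

We consider the linearised operator
\begin{equation}\label{LM}
\cL_Mh=2Q^+(M,h)-ML(h)-hL(M)
\end{equation}
at a Maxwellian $M$. Let $\Pi h$ be the element of
$\operatorname{span}\{M,v_iM,|v|^2M\}$ with the same total mass, momentum and
energy as $h$. For a sufficiently large fixed $l$, let
$\|h\|_Y=\|\la v^lM^{-1/2}h\|_{L^\infty(\T^3\times\R^3)}$. We use the following
standard result.

\begin{theorem}[\cite{Uka74}; see {\cite{DHWY17}} for this norm]\label{thm:Ukai}
The semigroup $U_t$ of the equation $\partial_th+v\cdot\nabla_xh=\cL_Mh$ on $\T^3$
satisfies $U_t\Pi=\Pi U_t=\Pi$ and
$\|U_t(1-\Pi)h\|_Y\le Ce^{-\lambda t}\|h\|_Y$ for some $C,\lambda>0$.
\end{theorem}

If $\cT h=\cL_Mh$, then $h(t,nx,v)$ solves the equation in this theorem. Since $n$
is an integer, this substitution preserves suprema and means over $\T^3$. So the
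estimate holds for $\cT$, uniformly in $n$. We transfer it to the norm
$\|\cdot\|_k$ by the splitting method of Gualdani, Mischler and Mouhot
\cite{GMM17}.

\begin{proposition}\label{prop:lin}
Let $k\ge16b_1$. There are $C_0,\lambda_0>0$, independent of $n$ and $T$, with the
following property. If $h\in X_k([0,T])$ satisfies
$\int_0^T\|h_t\|_{k+\gamma}\dd t<\infty$, $\cT h=\cL_Mh+S$ and $\Pi h_T=0$, then
\[
\|h_T\|_k\le C_0e^{-\lambda_0T}\|h_0\|_k+C_0\int_0^T\|S_t\|_k\dd t .
\]
\end{proposition}
\begin{proof}
Write $\cL_M=K-L(M)$, where $K$ has the kernel
\[
K(v,q)=2Q^+(\delta_q,M)(v)-M(v)|v-q|^\gamma .
\]
Let $K_1$ be the restriction of this kernel to $\{|v|,|q|\le R,\ |v-q|\ge1/R\}$,
and let $K_2=K-K_1$. By Lemma~\ref{lem:gain}(3), the kernel $K_1$ is bounded, so
$\|K_1h\|_Y\le C\|h\|_0$. For large $R$ we have
\begin{equation}\label{K2}
\int|K_2(v,q)|\la v^k\dd v\le\tfrac12L(M)(q)\la q^k\quad\forall q\in\R^3 .
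\end{equation}
Indeed, for $|q|$ larger than some $R_0$, Lemma~\ref{lem:Pov} and \eqref{L} give
this bound even for $K$. For $|q|\le R_0$, the left-hand side tends to $0$
uniformly as $R\to\infty$. This follows from Lemma~\ref{lem:gain}(3) near $v=q$,
and from Lemma~\ref{lem:Pov} with a larger exponent for $|v|>R$.

Let $\lambda_1=\frac14\inf L(M)>0$, and consider
\[
(\cT+L(M))h^1=K_2h^1+S,\qquad h^1|_{t=0}=h_0 .
\]
By \eqref{K2} and Duhamel's formula, iteration of this equation is a contraction,
with constant $2/3$, for the norm
$\int_0^Te^{\lambda_1t}\|L(M)h^1_t\|_k\dd t$. It therefore has a unique solution,
and
\begin{equation}\label{h1}
\|h^1_t\|_k\le Ce^{-\lambda_1t}\|h_0\|_k+C\int_0^te^{-\lambda_1(t-s)}\|S_s\|_k\dd s .
\end{equation}
Next, let $h^2$ solve $\cT h^2=\cL_Mh^2+K_1h^1$ in $Y$, with $h^2|_{t=0}=0$. By
Theorem~\ref{thm:Ukai},
\[
\|(1-\Pi)h^2_T\|_k\le C\|(1-\Pi)h^2_T\|_Y
\le C\int_0^Te^{-\lambda(T-s)}\|h^1_s\|_k\dd s .
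\]
The difference $d=h-h^1-h^2$ vanishes initially and solves
$(\cT+L(M))d=K_2d+K_1d$. Estimate \eqref{h1}, with essential suprema in $x$ and
with source $K_1d$, and Gr\"onwall's lemma give $d=0$. Hence
$h_T=(1-\Pi)h^1_T+(1-\Pi)h^2_T$. The claim follows for any
$\lambda_0<\min(\lambda,\lambda_1)$.
\end{proof}

\end{document}
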